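\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,algorithm,algpseudocode}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\ser}{\operatorname{ser}}
\newcommand{\req}{\operatorname{req}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Tight Bounds for Online Metric Matching\\ with Random Arrivals in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Online Metric Matching with Random Arrivals}
\institute{}
\maketitle

\begin{abstract}
In online metric matching, $n$ requests arrive one at a time. Each must be
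matched at once to one of $n$ known servers, and the total distance is to be
minimized. When the requests arrive in uniformly random order, the optimal
competitive ratio on general metrics is $\Theta(\log n)$. When they are
independent samples from one distribution, a constant ratio has recently been
obtained on every metric. This leaves open whether random order alone permits a
constant ratio on the line or in the plane.

We show that it does not, and we determine the correct order of growth. In every
normed space of fixed dimension, the optimal random-order competitive ratio is
$\Theta(\sqrt{\log n})$. The lower bound holds on the line, for all randomized
algorithms. The upper bound is $O(\sqrt{d\log n})$ in $d$-dimensional Euclidean
space. It comes from an algorithm in the reassignment model that follows the
offline optimum of a randomly tilted cost function.
\end{abstract}

\section{Introduction}

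An instance of \textit{Online Metric Matching} consists of a set $\cS$ of $n$
servers and a set $\cR$ of $n$ requests in a metric space. The servers are known
from the start and the requests are revealed one by one. On seeing a request
$r$, the algorithm must give it a free server $\mu(r)$, and this decision is
final. The algorithm pays $\ALG=\sum_r \dist(r,\mu(r))$. We write $\OPT$ for the
minimum cost of a perfect matching between $\cR$ and $\cS$. An algorithm is
\textit{$f$-competitive} if $\E[\ALG]\le f\cdot\OPT$ on every instance.

If an adversary chooses the arrival order, the optimal deterministic ratio is
$2n-1$~\cite{KP93,KMV94}. For randomized algorithms against an oblivious
adversary, Meyerson et al.~\cite{MNP06} obtained $O(\log^3 n)$ and Bansal et
al.~\cite{BBGN14} obtained $O(\log^2 n)$. The uniform metric gives a lower bound
of $\Omega(\log n)$.

Low-dimensional spaces have received special attention. Gupta and
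Lewi~\cite{GL12} gave a randomized $O(\log n)$-competitive algorithm for metrics
of constant doubling dimension. Gor, Roy and Varadarajan~\cite{GRV26} recently
rederived this bound in a reassignment framework, through a near-optimal
algorithm for hierarchically separated trees of bounded degree. On the line,
Raghvendra~\cite{Rag18} achieved $O(\log n)$ deterministically, and Peserico and
Scquizzato~\cite{PS23} proved a lower bound of $\Omega(\sqrt{\log n})$. Their
adversary relies on its control of the order: it exhausts the servers one scale
at a time, from fine to coarse.

The \textit{random-order model} removes this control. The adversary chooses
$\cR$, but the requests arrive in a uniformly random order, over which the
expectation is also taken. Raghvendra~\cite{Rag16} showed that the optimal ratio
on general metrics is then $\Theta(\log n)$. The lower bound uses many mutually
equidistant points, so it says nothing about a space of fixed dimension. In the
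more restrictive \textit{i.i.d.\ model}~\cite{GGPW19}, the requests are
independent samples from one distribution. There a constant ratio is now known
on every metric~\cite{FMV26,FK26,Const26}, even if the distribution is
unknown~\cite{Har26a}.

It is natural to ask where the line and the plane belong under random order. To
our knowledge, the literature contains no bound for them other than $\Omega(1)$
and $O(\log n)$.

\subsection{Our Contribution}

We answer this question up to a constant factor. Our first result says that the
lower bound of~\cite{PS23} survives when the adversary has no control over the
order.

\begin{theorem}\label{thm:lower}
Every randomized algorithm for online matching on the line has competitive ratio
$\Omega(\sqrt{\log n})$ in the random-order model.
\end{theorem}

Our second result is a matching upper bound.

\begin{theorem}\label{thm:upper}
There is a randomized algorithm for online matching in $d$-dimensional Euclidean
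space with competitive ratio $O(\sqrt{d\log n})$ in the random-order model. The
hidden constant is absolute.
\end{theorem}

Every normed space of positive dimension contains a line. By John's
theorem~\cite{John48}, every norm on $\RR^d$ is within a factor $\sqrt d$ of a
Euclidean norm. The two theorems therefore give the following.

\begin{corollary}
For every fixed $d\ge1$ and every norm on $\RR^d$, the optimal randomized
competitive ratio in the random-order model is $\Theta(\sqrt{\log n})$.
\end{corollary}

In particular, the constant ratios for i.i.d.\ arrivals cannot be extended to
random order, even on the line.

The new idea in Theorem~\ref{thm:lower} is to use multiplicity in place of
timing. Suppose a point holds $m$ servers and $m\pm O(1)$ requests. Under random
order, the exact surplus stays hidden until only about a $1/m$ fraction of the
input remains. By choosing the multiplicities, the adversary decides when each
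piece of information is released. We combine this with the dyadic structure and
the square-root cancellation across scales that underlie~\cite{PS23}.

The new idea in Theorem~\ref{thm:upper} is a stability property of minimum-cost
matchings. Add one random linear function to all edge costs, and reveal the
requests in $T$ arbitrary batches. We show that following the perturbed offline
optimum from batch to batch costs only $O(\sqrt{dT})\cdot\OPT$ in expectation
(Lemma~\ref{lem:batch}). Random order then lets us simulate $T=O(\log n)$ batches
at a constant-factor loss. Following the offline optimum is the Permutation
algorithm of~\cite{KP93,KMV94}, and stabilizing an optimizer by random costs is
familiar from online learning~\cite{KV05}.

Our bounds are tight for random order in fixed dimension only. We do not settle
whether $O(\log n)$ is achievable on general metrics under adversarial order.
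The algorithm uses linear structure, so it does not cover all doubling metrics,
and we do not determine the best dependence on $d$.

\section{Notation and Preliminaries}\label{sec:prelims}

Several servers or requests may share a location, and we regard them as distinct
items. We use the same symbol for an item and its location. A server is
\textit{free} if no request is assigned to it.

A \textit{matching of} $X\subseteq\cR$ pairs each request of $X$ with a distinct
server. For a set $P$ of request--server edges, $\len(P)$ is their total length.
An \textit{$M$-augmenting path} starts at a request not covered by $M$,
alternates between edges outside and inside $M$, and ends at a server not
covered by $M$. We write $\oplus$ for symmetric difference.

We use the following standard facts. Let $M$ be a matching of $X$ and $M'$ a
matching of $X'\supseteq X$. Then each $r\in X'\setminus X$ starts an
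$M$-augmenting path that is a connected component of $M\oplus M'$, and these
paths are vertex-disjoint. If $M'$ covers every server that $M$ covers, then all
other components are cycles.

\begin{lemma}\label{lem:nested}
Let $c$ be any real edge costs, $M$ a minimum-cost matching of $X$, and
$r\in\cR\setminus X$. For some $M$-augmenting path $P$ from $r$, the matching
$M\oplus P$ is a minimum-cost matching of $X\cup\{r\}$.
\end{lemma}

\begin{proof}
Let $M'$ be a minimum-cost matching of $X\cup\{r\}$, and let $P$ be the path from
$r$ in $M\oplus M'$. Then $M'\oplus P$ is a matching of $X$, so
$c(M'\oplus P)\ge c(M)$. Since $c(M\oplus P)+c(M'\oplus P)=c(M)+c(M')$, we get
$c(M\oplus P)\le c(M')$. \qed
\end{proof}

\subsection{The Reassignment Framework}

Bansal et al.~\cite{BBGN14} design their algorithm in a model where assignments
can be revised at a price. We use the pricing of Gor et al.~\cite{GRV26}. The
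first assignment of a request $r$ to a server $s$ costs $\dist(r,s)$, and moving
$r$ from $s$ to $s'$ costs $\dist(s,s')$.

Our algorithm moves many requests simultaneously, always ending with distinct
requests at distinct servers. Unlike in those papers, a move can leave a
previously used server free. Appendix~\ref{sec:conversion} shows that the
algorithm can still be turned into an online algorithm of no greater cost.

\section{Our Hard Instance on the Line}\label{sec:instance}

Let $K=2^{14}$ and assume $n\ge 3K^2$. Let $L\ge1$ be the largest integer with
$3K^{L+1}\le n$, so that $L=\Theta(\log n)$. Put $N=2^L$. All servers and requests
lie in $\{0,1,\dots,N\}$.

The \textit{level} $\lev(x)$ of a point is the largest $j\le L$ such that $2^j$
divides $x$. The endpoints $0$ and $N$ have level $L$, and we call the other
points \textit{interior}. For $0\le j<L$ there are $N/2^{j+1}$ points of level
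$j$. The \textit{parents} of an interior point $y$ of level $j$ are $y-2^j$ and
$y+2^j$. Both have level greater than $j$.

\paragraph{Servers.}
Place $K^{\lev(x)+1}$ servers at each point $x$. This uses
\[
2K^{L+1}+\sum_{j<L}2^{L-j-1}K^{j+1}\le 3K^{L+1}\le n
\]
servers. Place the remaining servers at $0$. Let $\ser(x)$ be the resulting
number of servers at $x$.

\paragraph{Requests.}
Each interior point $y$ draws an independent uniform sign
$\sigma_y\in\{-1,+1\}$. Start with $\ser(x)$ requests at every point $x$. Then,
for each interior $y$, add $2\sigma_y$ requests at $y$ and subtract $\sigma_y$
requests at each of its two parents. Let $\req(x)$ be the resulting number of
requests at $x$.

The total number of requests is still $n$, and $\E[\req(x)]=\ser(x)$. A point $x$
is a parent of at most $2\lev(x)$ points, so for every choice of signs
\begin{equation}\label{eq:many}
\req(x)\ \ge\ \ser(x)-2-2\lev(x)\ \ge\ \tfrac12K^{\lev(x)+1}.
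\end{equation}
The algorithm may know the entire construction, except for the signs.

\section{Our Algorithm for Euclidean Space}\label{sec:algorithm}

For $\theta\in\RR^d$, define the \textit{tilted cost} of an edge by
\[
c_\theta(r,s)=\|s-r\|+\ip{\theta}{s-r}.
\]
This cost is nonnegative when $\|\theta\|\le1$. The algorithm draws a single tilt
$\theta=au$ at the start. Here $u$ is a uniformly random unit vector, and $a$ is
uniform in $[\frac14,\frac12]$ and independent of $u$.

We divide the arrivals into phases. If $n_j$ requests are still to come at the
start of phase $j$, the phase consists of the next $m_j=\lceil n_j/2\rceil$ of
them. There are $T=\lfloor\log_2n\rfloor+1$ phases. Let $B_j$ be the set of
requests of phase $j$, and let $\cR_j=B_1\cup\dots\cup B_j$, with
$\cR_0=\emptyset$.

\subsection{Algorithm in Reassignment Model}

A request $r$ receives a \textit{provisional} server $p(r)$ when it arrives, and
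a \textit{final} server $s(r)$ when its phase ends. Algorithm~\ref{alg:main}
gives the details.

\begin{algorithm}[!htbp]
\caption{Tilted Reassignment Algorithm}\label{alg:main}
\begin{algorithmic}[1]
\State Draw $\theta$; set $M_0\gets\emptyset$
\For{$j=1,\dots,T$}
  \State $F_j\gets$ the servers not covered by $M_{j-1}$; \ $Q\gets\emptyset$
  \For{each request $r$ of phase $j$, when it arrives}
    \State Among the $Q$-augmenting paths $P$ from $r$ that end in $F_j$, choose one that minimizes $\len(P\setminus Q)$ \label{line:path}
    \State Assign $r$ to the last vertex $p(r)$ of $P$; \ $Q\gets Q\oplus P$
  \EndFor
  \State Extend $M_{j-1}$ to a matching $M_j$ of $\cR_j$ of minimum $c_\theta$-cost, by applying Lemma~\ref{lem:nested} to each request of $B_j$ in turn
  \State For $r\in B_j$, let $s(r)$ be the last vertex of the path from $r$ in $M_{j-1}\oplus M_j$
  \State Move every $r\in B_j$ from $p(r)$ to $s(r)$
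\EndFor
\end{algorithmic}
\end{algorithm}

The matchings $Q$ and $M_j$ are used only for bookkeeping. The servers covered by
$Q$ are exactly the provisional servers of the current phase, so $p(r)$ is free
when it is chosen. The matching $M_j$ covers every server of $M_{j-1}$, and
$r\mapsto s(r)$ is a bijection from $B_j$ to the newly covered servers. Hence,
after phase $j$, the occupied servers are exactly those covered by $M_j$.

Line~\ref{line:path} is the limiting case of Raghvendra's Robust Matching
rule~\cite{Rag16} in which removed edges earn no credit. We restart it in every
phase.

\section{Overview of Analysis}\label{sec:overview}

Consider first the instance of Section~\ref{sec:instance}. Each level sends one
unit of flow across each unit interval, in a random direction. These $L$
contributions largely cancel, so $\E[\OPT]\le N\sqrt L$.

An online algorithm cannot benefit from the cancellation. Look at the moment when
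a point $y$ of level $j$ has a large constant number of requests still to come.
Points of lower level hold far fewer requests, so nearly all of theirs have
arrived. Yet the sign $\sigma_y$ is still hidden by the sampling noise at $y$ and
at its parents. The algorithm therefore cannot have kept the right number of
servers free near $y$. Correcting the error costs $\Omega(2^j)$ in expectation,
which is $\Omega(N)$ per level. One edge might help to correct errors at many
levels. We measure the errors with test functions chosen so that each edge is
charged at most three times its length in total. This gives
$\E[\ALG]=\Omega(NL)$. The proof is in Appendix~\ref{sec:lower}.

For Algorithm~\ref{alg:main}, the main task is to bound $\sum_r\|s(r)-r\|$. The
difficulty is that a long augmenting path can have almost zero net cost, so its
length cannot be charged to the growth of the optimum. However, its net cost is
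an affine function of $\theta$ with gradient $s(r)-r$. If such paths have a large
total displacement, a small change of $\theta$ would make them profitable. The
optimal value, which is a concave function of $\theta$, must then bend sharply
near $\theta$. A bounded concave function bends little at a random point. For a
step size $b$, this gives a total cost of $O(\sqrt d)\cdot(1/b+bT)\cdot\OPT$, and
we take $b$ of order $1/\sqrt T$. Random order is needed only to compare the
provisional assignments with the final ones. The proof is in
Appendix~\ref{sec:upper}.

\appendix
\section*{Appendix}

\section{Analysis of the Hard Instance}\label{sec:lower}

We prove Theorem~\ref{thm:lower}, using the instance of
Section~\ref{sec:instance}. Until Appendix~\ref{sec:lower-ratio}, we fix the
random bits of the algorithm and treat it as deterministic. Expectations are over
the signs and the arrival order.

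\subsection{Cost of the Optimal Matching}

\begin{lemma}\label{lem:opt}
$\E[\OPT]\le N\sqrt L$.
\end{lemma}

\begin{proof}
For $z\in\{0,\dots,N-1\}$, let $f(z)=\sum_{x\le z}(\req(x)-\ser(x))$. If requests
and servers are matched in sorted order, exactly $|f(z)|$ edges cross the
interval $[z,z+1]$. Thus $\OPT\le\sum_z|f(z)|$.

A point $y$ of level $j<L$ contributes $-\sigma_y$ to $f(z)$ if
$y-2^j\le z<y$, and $\sigma_y$ if $y\le z<y+2^j$. Otherwise it contributes
nothing. For each $j<L$, the intervals $[y-2^j,y+2^j)$ with $\lev(y)=j$ partition
$[0,N)$. So $f(z)$ is a sum of $L$ independent uniform signs, and
$\E|f(z)|\le\sqrt L$. \qed
\end{proof}

\subsection{Unavoidable Imbalances}

We generate the random order as follows. Each request receives an independent
uniform \textit{stamp} in $[0,1]$, and requests arrive in decreasing order of
their stamps. For $0\le j<L$, put
\[
q_j=\frac1{16K^j}.
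\]
A request is \textit{$j$-late} if its stamp is at most $q_j$, and
\textit{$j$-early} otherwise. Let $\cS_j$ be the set of servers that are free
just after all $j$-early requests have been served. Since the final matching is
perfect,
\begin{equation}\label{eq:free}
\cS_j=\{\mu(r): r\text{ is $j$-late}\}.
\end{equation}

For an interior point $y$ of level $j$, define the \textit{tent}
\[
\tau_y(x)=\max\{0,\ 2^{j-1}-|x-y|\}
\]
and the \textit{imbalance}
\[
Y_y=2^{j-1}\cdot\#\{\text{$j$-late requests at }y\}-\sum_{s\in\cS_j}\tau_y(s).
\]
We will show that no algorithm can keep $|Y_y|$ small. We first record a standard
estimate, in which $\TV$ denotes total variation distance.

\begin{lemma}\label{lem:binomial}
If $v=mp(1-p)>0$, then
$\TV(\mathrm{Bin}(m,p),\mathrm{Bin}(m+1,p))\le 1/\sqrt v$.
\end{lemma}

\begin{proof}
Let $X\sim\mathrm{Bin}(m,p)$. The law $\mathrm{Bin}(m+1,p)$ is a mixture of the
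laws of $X$ and $X+1$, so the distance is at most $\TV(X,X+1)$. As the law of $X$
is unimodal, this equals $\max_k\Pr[X=k]$. For $|t|\le\pi$,
\[
|\E e^{itX}|=\bigl(1-4p(1-p)\sin^2(t/2)\bigr)^{m/2}\le e^{-2vt^2/\pi^2}.
\]
Fourier inversion now gives
$\Pr[X=k]\le\frac1{2\pi}\int_{\RR}e^{-2vt^2/\pi^2}dt=\sqrt{\pi/(8v)}$. \qed
\end{proof}

The next proof uses the two-point method from statistics, applied to one sign at
a time as in Assouad's lemma (see~\cite{Yu97}).

\begin{lemma}\label{lem:imbalance}
If $y$ is an interior point of level $j$, then $\E|Y_y|\ge2^{j-1}$.
\end{lemma}

\begin{proof}
Condition on all signs other than $\sigma_y$. Let $H$ be the sequence of
locations of the $j$-early requests, in order of arrival. The sequence $H$
determines $\cS_j$ and the number of $j$-early requests at $y$. Also, $\req(y)$
is a constant plus $2\sigma_y$. Hence
\[
Y_y=2^j\sigma_y-g(H)
\]
for some function $g$ that does not depend on $\sigma_y$.

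Let $P_+$ and $P_-$ be the laws of $H$ given $\sigma_y=+1$ and $\sigma_y=-1$.
Every real number $g$ satisfies $|2^j-g|+|2^j+g|\ge2^{j+1}$. Therefore
\begin{align*}
\E|Y_y|&=\frac12\sum_H\Bigl(P_+(H)\,|2^j-g(H)|+P_-(H)\,|2^j+g(H)|\Bigr)\\
&\ge2^j\sum_H\min\{P_+(H),P_-(H)\}\ =\ 2^j\bigl(1-\TV(P_+,P_-)\bigr).
\end{align*}

It remains to show that $\TV(P_+,P_-)\le\frac12$. Given the signs, the numbers of
$j$-early requests at the points $x$ are independent, with laws
$\mathrm{Bin}(\req(x),1-q_j)$. Given these numbers, $H$ is a uniformly random
arrangement of the corresponding multiset, whatever the signs are. So
$\TV(P_+,P_-)$ is at most the sum, over $x$, of the distances between the two
binomial laws at $x$.

Flipping $\sigma_y$ changes $\req(y)$ by $4$ and the count at each parent by $2$.
It changes no other count. By the triangle inequality, we need to add up eight
distances of the kind in Lemma~\ref{lem:binomial}. In each of them,
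$m\ge K^{j+1}/2$ by~\eqref{eq:many}, and so
\[
v=mq_j(1-q_j)\ge\frac{K}{32}\cdot\frac12=256.
\]
Thus $\TV(P_+,P_-)\le8/16$. \qed
\end{proof}

\subsection{Charging the Imbalances to the Matching}

The level of a request is the level of its location. A \textit{$j$-straggler} is
a $j$-late request of level less than $j$. Let $G_j$ be the number of
$j$-stragglers. Then
\begin{equation}\label{eq:stragglers}
\E[G_j]=\sum_{i<j}\frac N{2^{i+1}}\,K^{i+1}q_j
\le\frac N{16\cdot2^j}\sum_{l\ge0}\Bigl(\frac2K\Bigr)^l
\le\frac N{8\cdot2^j}.
\end{equation}

\begin{lemma}\label{lem:charge}
For every outcome of the signs and stamps,
\[
\sum_{y\text{ interior}}|Y_y|\ \le\ 3\,\ALG+\sum_{j<L}2^{j-1}G_j.
\]
\end{lemma}

\begin{proof}
Let $y$ have level $j<L$. Among the points of level at least $j$, the tent
$\tau_y$ is nonzero only at $y$, where it equals $2^{j-1}$. By~\eqref{eq:free},
\[
Y_y=\sum_{\substack{r\ j\text{-late}\\ \lev(r)\ge j}}
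\bigl(\tau_y(r)-\tau_y(\mu(r))\bigr)
-\sum_{r\ j\text{-straggler}}\tau_y(\mu(r)).
\]
The tents of level $j$ have disjoint supports and height $2^{j-1}$. Writing
\[
\chi_j(r)=\sum_{y:\,\lev(y)=j}|\tau_y(r)-\tau_y(\mu(r))|,
\]
we obtain
\begin{equation}\label{eq:level}
\sum_{y:\,\lev(y)=j}|Y_y|\le\sum_{r:\,\lev(r)\ge j}\chi_j(r)+2^{j-1}G_j.
\end{equation}

Fix a request $r$ and let $D=|r-\mu(r)|$. It appears on the right
of~\eqref{eq:level} in two ways.
\begin{itemize}
\item Suppose $j=\lev(r)$. The tents of level $j$ are $1$-Lipschitz and have
disjoint supports, so $\chi_j(r)\le D$.
\item Suppose $j<\lev(r)$. Then $r$ is at distance at least $2^j$ from every
point of level $j$. All tents of that level vanish at $r$, and one of them can be
nonzero at $\mu(r)$ only if $D>2^{j-1}$. In that case $\chi_j(r)\le2^{j-1}$.
\end{itemize}
The terms of the second kind add up to at most
$\sum_{j:\,2^{j-1}<D}2^{j-1}\le2D$. So $r$ is charged at most $3D$ in total, and
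summing~\eqref{eq:level} over $j$ proves the lemma. \qed
\end{proof}

\subsection{Lower Bound on the Competitive Ratio}\label{sec:lower-ratio}

There are $N/2^{j+1}$ points of level $j$, so Lemma~\ref{lem:imbalance} gives
$\E\sum_y|Y_y|\ge LN/4$. By~\eqref{eq:stragglers}, we have
$\E\sum_j2^{j-1}G_j\le LN/16$. Lemmas~\ref{lem:charge} and~\ref{lem:opt} now
yield
\[
\E[\ALG]\ \ge\ \frac13\Bigl(\frac{LN}4-\frac{LN}{16}\Bigr)
\ =\ \frac{LN}{16}\ \ge\ \frac{\sqrt L}{16}\,\E[\OPT].
\]
This holds for every setting of the algorithm's random bits, and hence also on
average over them. An $f$-competitive algorithm satisfies
$\E[\ALG\mid\sigma]\le f\cdot\OPT$ for every sign vector $\sigma$. Averaging over
$\sigma$ gives $f\ge\sqrt L/16=\Omega(\sqrt{\log n})$, which proves
Theorem~\ref{thm:lower}. \qed

\begin{remark}
Coinciding points are not essential. Shifting each server and request by an
independent uniform amount in $[0,1/n]$ makes all points distinct almost surely,
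and changes the cost of any matching by at most $1$. The shifts reveal nothing,
since an algorithm could generate them itself.
\end{remark}

\section{Analysis of the Reassignment Algorithm}\label{sec:upper}

We prove Theorem~\ref{thm:upper}. For each phase $j$, let
\[
\alpha_j=\sum_{r\in B_j}\|p(r)-r\|
\qquad\text{and}\qquad
\beta_j=\sum_{r\in B_j}\|s(r)-r\|.
\]
The first assignments of phase $j$ cost $\alpha_j$. By the triangle inequality,
the moves at its end cost at most $\alpha_j+\beta_j$. So Algorithm~\ref{alg:main}
pays at most
\begin{equation}\label{eq:total}
\sum_{j=1}^T(2\alpha_j+\beta_j).
\end{equation}

\subsection{Bounding the Final Assignments}\label{sec:final}

In this subsection the arrival order is fixed and arbitrary. For $z\in\RR^d$, let
$V_j(z)$ be the minimum $c_z$-cost of a matching of $\cR_j$. As a minimum of
affine functions, $V_j$ is concave. It is nonnegative on the unit ball, and
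$V_0=0$. Define its second difference
\[
\Gamma_j(\theta,h)=2V_j(\theta)-V_j(\theta+h)-V_j(\theta-h).
\]
The following lemma is the central step of the analysis.

\begin{lemma}\label{lem:stability}
For every phase $j$ and every $h\in\RR^d$ with $\|h\|\le\frac12$,
\[
\sum_{r\in B_j}|\ip h{s(r)-r}|\ \le\
V_j(\theta)-V_{j-1}(\theta)+\Gamma_{j-1}(\theta,h).
\]
\end{lemma}

\begin{proof}
Write $M=M_{j-1}$ and $M'=M_j$. The components of $M\oplus M'$ are cycles and, for
each $r\in B_j$, a path $P_r$ from $r$ to $s(r)$. Put
\[
v_r=s(r)-r,\qquad \nu_r=c_\theta(P_r\cap M')-c_\theta(P_r\cap M).
\]
Switching $M$ along a cycle gives another matching of $\cR_{j-1}$, which cannot
have smaller $c_\theta$-cost. Hence
\begin{equation}\label{eq:net}
\sum_{r\in B_j}\nu_r\le c_\theta(M')-c_\theta(M)=V_j(\theta)-V_{j-1}(\theta).
\end{equation}

Each inner vertex of $P_r$ lies on one edge of $M$ and one edge of $M'$. The
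linear terms in the tilted costs therefore telescope, and for every $z$,
\[
c_z(P_r\cap M')-c_z(P_r\cap M)=\nu_r+\ip{z-\theta}{v_r}.
\]
Let $X\subseteq B_j$ and $\|z\|\le1$. The paths are vertex-disjoint, so switching
$M$ along all $P_r$ with $r\in X$ gives a matching of $\cR_{j-1}\cup X$. Deleting
its edges at $X$ leaves a matching of $\cR_{j-1}$. The deletion does not increase
the cost, because $c_z\ge0$. Therefore
\begin{equation}\label{eq:subset}
V_{j-1}(z)\le c_z(M)+\sum_{r\in X}\bigl(\nu_r+\ip{z-\theta}{v_r}\bigr).
\end{equation}

Let $X^+=\{r\in B_j:\ip h{v_r}\ge0\}$ and $X^-=B_j\setminus X^+$.
Apply~\eqref{eq:subset} with $(z,X)=(\theta-h,X^+)$ and with
$(z,X)=(\theta+h,X^-)$. Both values of $z$ lie in the unit ball. We get
\begin{align*}
\sum_{r\in X^+}|\ip h{v_r}|&\le c_{\theta-h}(M)-V_{j-1}(\theta-h)+\sum_{r\in X^+}\nu_r,\\
\sum_{r\in X^-}|\ip h{v_r}|&\le c_{\theta+h}(M)-V_{j-1}(\theta+h)+\sum_{r\in X^-}\nu_r.
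\end{align*}
Add the two inequalities. The lemma follows from~\eqref{eq:net} and from
$c_{\theta-h}(M)+c_{\theta+h}(M)=2c_\theta(M)=2V_{j-1}(\theta)$. \qed
\end{proof}

We apply Lemma~\ref{lem:stability} in two directions. The first is the direction
$u$ of $\theta=au$. The second, needed only if $d\ge2$, is a unit vector $w$ that
is chosen uniformly among those orthogonal to $u$, independently of $a$. The
vector $w$ appears only in the analysis.

\begin{lemma}\label{lem:curvature}
For every $j$ and every $0<b\le\frac14$,
\[
\E[V_j(\theta)]\le\OPT,\qquad
\E[\Gamma_j(\theta,bu)]\le16b^2\OPT,\qquad
\E[\Gamma_j(\theta,bw)]\le16b^2\OPT.
\]
\end{lemma}

\begin{proof}
Let $\Psi(x)=\E_u[V_j(xu)]$ for $x\in[-1,1]$. This function is concave, even and
nonnegative, so it is nonincreasing on $[0,1]$. Also $\Psi(0)=V_j(0)\le\OPT$,
since an optimal matching of $\cR$ restricts to a matching of $\cR_j$. This
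proves the first claim, as $\E[V_j(\theta)]=\E[\Psi(a)]$.

By concavity, the slope of any chord of $\Psi$ inside $[0,\frac34]$ is at least
the slope of the chord over $[\frac34,1]$, which is at least $-4\,\OPT$. Thus
\begin{equation}\label{eq:lipschitz}
0\le\Psi(x)-\Psi(x')\le4(x'-x)\,\OPT
\qquad\text{for }0\le x\le x'\le\tfrac34.
\end{equation}

For the second claim, put $\delta(x)=\Psi(x)-\Psi(x+b)$ for $x\in[0,\frac12]$.
By~\eqref{eq:lipschitz}, $0\le\delta(x)\le4b\,\OPT$. Since $a$ has density $4$ on
$[\frac14,\frac12]$,
\begin{align*}
\E[\Gamma_j(\theta,bu)]&=4\int_{1/4}^{1/2}\bigl(\delta(x)-\delta(x-b)\bigr)dx\\
&=4\int_{1/2-b}^{1/2}\delta(x)\,dx-4\int_{1/4-b}^{1/4}\delta(x)\,dx
\ \le\ 16b^2\OPT.
\end{align*}

For the third claim, fix $a$ and let $a'=\sqrt{a^2+b^2}$. Then $a'\le\frac34$ and
$a'-a\le b^2/(2a)\le2b^2$. By rotation invariance, each of $au+bw$ and $au-bw$ is
uniform on the sphere of radius $a'$. So~\eqref{eq:lipschitz} gives
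\[
\E[\Gamma_j(\theta,bw)\mid a]=2\bigl(\Psi(a)-\Psi(a')\bigr)\le16b^2\OPT.
\]
This completes the proof. \qed
\end{proof}

\begin{lemma}\label{lem:batch}
For every arrival order, $\E_\theta\sum_{j=1}^T\beta_j\le22\sqrt{dT}\cdot\OPT$.
\end{lemma}

\begin{proof}
Let $\omega$ be one coordinate of a uniformly random unit vector in $\RR^k$. Then
$\E\omega^2=1/k$ and $\E\omega^4=3/(k(k+2))\le3/k^2$. H\"older's inequality gives
\[
\E|\omega|\ge(\E\omega^2)^{3/2}/(\E\omega^4)^{1/2}\ge1/\sqrt{3k}.
\]
Apply this in the $(d-1)$-dimensional space orthogonal to $u$. For every
$v\in\RR^d$, splitting $v$ into its parts parallel and orthogonal to $u$ yields
\[
\|v\|\le|\ip uv|+\sqrt{3d}\ \E_w|\ip wv|,
\]
where the last term is omitted if $d=1$.

The servers $s(r)$ do not depend on $w$. So we may use this bound with
$v=s(r)-r$, and then apply Lemma~\ref{lem:stability} with $h=bu$ and with $h=bw$.
Together with Lemma~\ref{lem:curvature}, this gives
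\[
\E[\beta_j]\le\frac{1+\sqrt{3d}}b
\Bigl(\E[V_j(\theta)-V_{j-1}(\theta)]+16b^2\OPT\Bigr).
\]
When we sum over $j$, the differences telescope to $\E[V_T(\theta)]\le\OPT$. With
$b=1/(4\sqrt T)$, we obtain
\[
\E\sum_j\beta_j\le(1+\sqrt{3d})\Bigl(\frac1b+16bT\Bigr)\OPT
=8(1+\sqrt{3d})\sqrt T\cdot\OPT,
\]
and $8(1+\sqrt{3d})\le22\sqrt d$. \qed
\end{proof}

The sizes of the phases played no role here. Lemma~\ref{lem:batch} holds for any
division of an adversarial request sequence into $T$ batches.

\subsection{Bounding the Provisional Assignments}

We now use the random order. The argument is that of Raghvendra~\cite{Rag16},
applied to two consecutive phases instead of the whole input. Set
$B_{T+1}=\emptyset$, $m_{T+1}=0$ and $\beta_{T+1}=0$.

\begin{lemma}\label{lem:provisional}
For every phase $j$, $\E[\alpha_j]\le4\,\E[\beta_j+\beta_{j+1}]$.
\end{lemma}

\begin{proof}
Consider the path chosen in Line~\ref{line:path} for the $i$th request $r$ of the
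phase. Let $\phi_i$ be the total length of the edges it adds to $Q$, and $\psi_i$
the total length of those it removes. The triangle inequality gives
$\|p(r)-r\|\le\phi_i+\psi_i$. Since $Q$ starts empty, $\sum_i(\phi_i-\psi_i)$
equals $\len(Q)$ at the end of the phase, which is nonnegative. Hence
\[
\alpha_j\le2\sum_{i=1}^{m_j}\phi_i.
\]

Condition on $\theta$, on the ordered list of requests before phase $j$, and on
the unordered set $B=B_j\cup B_{j+1}$. This fixes $F_j$, and the requests of $B$
still arrive in uniformly random order. Let $Q^*$ be a minimum-length matching of
$B$ into $F_j$. It is also fixed by the conditioning.

Condition further on the first $i-1$ requests of the phase and their order. This
fixes the current $Q$. Each of the $m_j+m_{j+1}-i+1$ remaining requests of $B$
starts a $Q$-augmenting path in $Q\oplus Q^*$, and this path ends in $F_j$. These
paths are vertex-disjoint, and their edges outside $Q$ belong to $Q^*$. So their
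values of $\len(P\setminus Q)$ add up to at most $\len(Q^*)$.

The next request is uniform among the remaining ones, and the algorithm chooses
the best path for it. The conditional expectation of $\phi_i$ is therefore at
most
\[
\frac{\len(Q^*)}{m_j+m_{j+1}-i+1}\le\frac{\len(Q^*)}{m_{j+1}+1}.
\]
At least $m_j-1$ requests remain after phase $j$, so $m_{j+1}\ge(m_j-1)/2$ and
$m_j\le2(m_{j+1}+1)$. Summing over $i$ and removing the conditioning gives
$\E[\alpha_j]\le4\,\E[\len(Q^*)]$.

Finally, in every outcome the map $r\mapsto s(r)$ matches $B$ into $F_j$. Hence
$\len(Q^*)\le\beta_j+\beta_{j+1}$. \qed
\end{proof}

\subsection{Conversion to Online Algorithm}\label{sec:conversion}

\begin{lemma}\label{lem:conversion}
There is an online algorithm with irrevocable assignments whose cost, for every
arrival order and every $\theta$, is at most that of Algorithm~\ref{alg:main}.
\end{lemma}

\begin{proof}
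We use a standard lazy simulation. The online algorithm runs
Algorithm~\ref{alg:main} internally. It maintains a bijection $\pi$ from the
servers that are free in the simulation to the servers that are really free.
Initially $\pi$ is the identity. Let $\Phi=\sum_s\|s-\pi(s)\|$, summed over the
domain of $\pi$.

When the simulation assigns a new request $r$ to $p=p(r)$, the online algorithm
sets $\mu(r)=\pi(p)$ and removes $p$ from the domain of $\pi$. It pays at most
$\|r-p\|+\|p-\pi(p)\|$, which is the simulated cost plus the decrease in $\Phi$.

At the end of phase $j$, the online algorithm pays nothing and only updates
$\pi$. Let $U=\{p(r):r\in B_j\}$ and $U'=\{s(r):r\in B_j\}$. The arcs
$p(r)\to s(r)$ form vertex-disjoint directed cycles (possibly loops) and paths.
The paths start at the servers of $U\setminus U'$, which become free in the
simulation. They end at the servers of $U'\setminus U$, which cease to be free.
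For each path from $s$ to $s'$, set $\pi(s)$ to the old value of $\pi(s')$, and
remove $s'$ from the domain. This raises $\Phi$ by at most $\|s-s'\|$, which is
at most the cost of the moves on that path.

In every step, then, the online cost plus the change in $\Phi$ is at most the
simulated cost. Since $\Phi$ starts at $0$ and is never negative, the lemma
follows. \qed
\end{proof}

\subsection{Competitive Ratio}

By Lemma~\ref{lem:conversion}, the bound~\eqref{eq:total} and
Lemma~\ref{lem:provisional},
\[
\E[\ALG]\le\sum_{j=1}^T\E\bigl[8(\beta_j+\beta_{j+1})+\beta_j\bigr]
\le17\,\E\sum_{j=1}^T\beta_j.
\]
The tilt $\theta$ is independent of the arrival order, so we may apply
Lemma~\ref{lem:batch} to each order and average. We conclude that
\[
\E[\ALG]\le374\sqrt{d\,(\lfloor\log_2n\rfloor+1)}\cdot\OPT,
\]
which proves Theorem~\ref{thm:upper}. \qed

\section{Other Related Work}\label{sec:other}

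Several papers study specific algorithms under random order. Gairing and
Klimm~\cite{GK19} showed that the greedy algorithm has a polynomial competitive
ratio in this model. Duppala, Sankararaman and Xu~\cite{DSX22} analyzed
randomized greedy on the uniform metric.

Ascher et al.~\cite{ABCG26} study a non-bipartite problem on the line in which
all participants arrive online. They find that no algorithm has a bounded ratio
under random order, while unknown i.i.d.\ arrivals admit $O(\log^2n)$. Their
problem has no servers known in advance. Theorem~\ref{thm:lower} separates the
two arrival models for the classical bipartite problem.

For deterministic algorithms under adversarial order, Nayyar and
Raghvendra~\cite{NR17} showed that Robust Matching is within a factor
$O(\log^2n)$ of the best possible ratio on each metric.

The recourse model~\cite{GKS20} counts the number of reassignments instead of
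charging for their length. In that model, Harada~\cite{Har26b} recently obtained
a constant ratio on the line with $O(\sqrt{\log n})$ amortized recourse.

\end{document}
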